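\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsfonts,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\kk}{\Bbbk}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
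\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\cone}{\operatorname{Cone}}
\newcommand{\Kh}{\mathit{Kh}}

\title{Steenrod squares on the Khovanov homology of infinite braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The closures of all complete positive infinite braids on $n$ strands have the same Lipshitz--Sarkar homotopy type, that of the stable torus link $T(n,\infty)$. We give closed formulas for the action of the whole mod 2 Steenrod algebra on its homology, for every $n$. This action was previously known for $n\le3$. As a consequence, every Steenrod square is nonzero on the Khovanov homology of some torus knot. The proof lifts the link-splitting deformation of the categorified Jones--Wenzl projector to spectra.
\end{abstract}

\section{Introduction}
\label{sec_intro}

Cooper and Krushkal \cite{CK} categorified the Jones--Wenzl projector by a complex $\PP_n$, and Rozansky \cite{Roz} obtained this complex from the infinite twist $\T^\infty$ on $n$ strands. Its closure computes the stable Khovanov homology of the torus links $T(n,m)$ as $m\to\infty$. Gorsky, Oblomkov and Rasmussen \cite{GOR} proposed a Koszul complex as a model for these groups.

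Lipshitz and Sarkar \cite{LS} refined the Khovanov homology of a link $L$ to a spectrum $\X(L)$. The spectra of torus links also stabilize, to a spectrum $\X(\overline{\T^\infty})$ \cite{Wil,LOS}. Islambouli and Willis \cite{IW} showed that this limit is universal: it arises from any infinite positive braid that is \emph{complete}, meaning that each generator occurs infinitely often. It is therefore natural to ask what $\X(\overline{\T^\infty})$ contains beyond its homology groups. For $n=2$ it is a wedge of spheres and Moore spectra. For $n=3$ it carries a nonzero $\Sq^2$, first seen on $T(3,4)$ in \cite{LS2}. Its homotopy type in this case was conjectured by Lobb, Orson and Sch\"utz \cite{LOS} and established by Stoffregen and Willis \cite{SW}. For general $n$ we know of no earlier formula, even a conjectural one, for $\Sq^2$.

In this paper we compute all Steenrod squares for all $n$. An overline will always denote the braid closure. The spectrum $\X(\overline{\T^\infty})$ is the endomorphism ring of a spectral projector \cite{SW}, so
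\[K_n:=H_*(\X(\overline{\T^\infty});\F)\]
is a ring. It is bigraded by quantum and homological degree $(q,t)$, with the unit in degree $(0,0)$. It is the cohomology of the degreewise Spanier--Whitehead dual, that is, the stable Khovanov homology of the left-handed torus links. As such it carries operations $\Sq^i$ of degree $(0,-i)$, and $\Sq=\sum_i\Sq^i$ is a ring homomorphism.

\begin{theorem}
\label{main}
The ring $K_n$ is generated by classes $u_k$ of degree $(2k+2,2k)$ for $0\le k<n$, and $\xi_j$ of degree $(2j+4,2j+1)$ for odd $0<j<n$. Each is the only nonzero class of its degree. For odd $j$ put
\[\tau_j=\sum_{\substack{a+b=j\\ a<b}}u_au_b,\qquad \mu_j=\sum_{\substack{a+b=j-1\\ a,b\ \mathrm{odd}}}u_a\xi_b .\]
Then $\Sq(u_0)=u_0$, and for odd $j$
\begin{equation}
\label{main eqn}
\Sq(u_j)=u_j,\qquad \Sq(u_{j+1})=u_{j+1}+\tau_j,\qquad \Sq(\xi_j)=\xi_j+\tau_j+\mu_j .
\end{equation}
The Steenrod squares on the dual space $\Kh(T(n,\infty);\F)$ are the transposes of these operations.
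\end{theorem}

To apply (\ref{main eqn}) to an arbitrary class one needs the relations in $K_n$.

\begin{theorem}
\label{ring}
The ring $K_n$ is commutative, with defining relations
\begin{equation}
\label{ring eqn}
u_k^2=0\quad(2k<n),\qquad\qquad \xi_j^2=\sum_{j/2<k\le j}u_k^2\,u_{2j+1-2k}.
\end{equation}
A basis is given by the monomials that are square-free in the $\xi_j$ and in the $u_k$ with $2k<n$.
\end{theorem}

The additive part of Theorem \ref{ring} is the mod 2 form of the prediction of \cite{GOR}, which we derive along the way. The product differs from that of the Koszul model, in which $\xi_j^2=0$. Together the two theorems give the matrix of every mod 2 Steenrod operation. Here is one consequence for finite links.

\begin{corollary}
\label{all squares}
Let $\B$ be a complete positive infinite braid on $n\ge2i$ strands, and let $\B_\ell$ consist of its first $\ell$ crossings. Then $\Sq^i\neq0$ on $\Kh(\overline{\B_\ell};\F)$ for all large $\ell$. In particular $\Sq^i\ne0$ on $\Kh(T(n,m);\F)$ for all large $m$.
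\end{corollary}

We do not determine the full homotopy type of $\X(\overline{\T^\infty})$, nor the operations at odd primes.

The proof uses the link-splitting deformation, or $y$-ification, of Batson--Seed \cite{BS} and Gorsky--Hogancamp \cite{GH}, which has a parameter $y_i$ for each strand. Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW} computed the deformed stable homology over $\mathbb{Q}$. They found that the dots $x_i$ on the strands are interpolated by the polynomial $u(z)=\sum u_kz^k$, in the sense that $x_i=u(y_i)$. We need their presentation 2-locally, and prove it by an induction modeled on Hogancamp's work \cite{Hog,Hog2}. The new point is that the deformed ring exists at the level of spectra, and that its parameters satisfy
\[\Sq(y_i)=y_i+x_iy_i^2,\]
because $x_iy_i$ behaves as a first Chern class. Thus the total square moves the interpolation nodes $y_i$ and fixes the values $x_i$. Formula (\ref{main eqn}) records the effect of this motion on the interpolating polynomial and on its relations.

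Section \ref{sec_bkgrnd} fixes conventions for projectors, their deformations and their spectra. Section \ref{sec_ring} proves Theorem \ref{ring}, and Section \ref{sec_sq} proves Theorem \ref{main}. Section \ref{sec_cor} contains consequences, including Corollary \ref{all squares}.

\section{Background and Conventions}
\label{sec_bkgrnd}

\subsection{Complexes of Diagrams and the Categorified Projector}

Let $\kk=\Z_{(2)}[h]$. We use Bar-Natan's category \cite{BN} of crossingless $(n,n)$-tangles and dotted cobordisms for the Frobenius algebra $\kk[x]/(x^2-hx)$. Its morphism spaces form the arc algebra of \cite{Khov}, deformed by $h$. Khovanov homology is the case $h=0$. All the constructions in this subsection and the next also make sense after setting $h=0$ or $2=0$.

Diagrams are multiplied by juxtaposition from left to right. The identity diagram is $\one$ and the Temperley--Lieb generators are $e_i$. A \emph{turnback diagram} is a diagram with fewer than $n$ through-strands. Identity maps have $q$-degree 0, saddles have $q$-degree 1, and dots and $h$ have $q$-degree 2.

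A \emph{complex} is a bounded below complex of direct sums, possibly infinite, of shifted diagrams. Its differential has degree $(0,-1)$, and $\{q,t\}$ denotes a shift. The complex of homogeneous maps $\Hom(\one,M)$ is the Khovanov complex of the closure of $M$. The \emph{defect} of a homogeneous element is $q-t$, so differentials raise the defect by one.

Let $x_i$ and $x_i'$ be the dots at the $i$th left and right endpoints. Put $X_i=x_i$ for odd $i$ and $X_i=h-x_i$ for even $i$, and define $X_i'$ likewise. Let $b:e_i\to\one$ be the saddle, and let $b^*:\one\to e_i$ be $(-1)^{i-1}$ times the saddle. By neck cutting, both $bb^*$ and $b^*b$ equal $X_i-X'_{i+1}$. Crossings are normalized as
\[\sigma_i=\big(e_i\{1,1\}\xrightarrow{\,b\,}\one\big),\qquad \sigma_i^{-1}=\big(\one\xrightarrow{\,b^*}e_i\{-1,-1\}\big).\]
The braid relations then hold without shifts. When a turnback is pulled through a positive braid, each Reidemeister I move contributes $\{2,1\}$ and each Reidemeister II move contributes $\{1,1\}$, as in \cite{IW}. Our complexes are dual to those of \cite{IW}, since they model chains on $\X$ and not cochains.

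\begin{definition}
A \emph{projector} is a complex $\PP$ with a chain map $\iota:\one\to\PP$ such that $\cone(\iota)$ is homotopy equivalent to a complex of turnback diagrams and $\PP e_i\simeq0$ for all $i$.
\end{definition}

We use the following standard properties \cite{CK,Roz,Hog}. If $M$ is a complex of turnback diagrams and $Ne_i\simeq0$ for all $i$, then $MN$, $NM$ and $\Hom(M,N)$ are acyclic. Hence a projector is unique up to an equivalence compatible with $\iota$, it absorbs braids, and $\End(\PP)\simeq\Hom(\one,\PP)$. The infinite twist is a projector whose only term in degrees $t\le0$ is $\one$.

\subsection{The Link-Splitting Deformation}
\label{sec_y}

We follow \cite{GH,BGHW}. Let $y_1,\dots,y_n$ be variables of degree $(-2,-2)$, and so of defect zero. The notation $C[[y]]$ refers to homogeneous power series.

\begin{definition}
A \emph{$y$-ified complex} with permutation $w$ is a complex $(M,d)$ together with an element $D\in\End(M)[[y]]$ of degree $(0,-1)$ such that $D\equiv d$ modulo $y$ and $D^2=\sum_iy_i(X_i-X'_{w(i)})$.
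\end{definition}

Maps between two such objects with the same permutation form a complex $\Hom^y(M,N)=\Hom(M,N)[[y]]$, with differential $[D,-]$. In a product $MN$ the variables of $N$ are relabeled along the strands of $M$. The operator $\partial D/\partial y_i$ is a homotopy between $X_i$ and $X'_{w(i)}$.

\begin{lemma}
\label{complete}
Let $C=C_0[[y]]$ have a $y$-linear differential deforming that of $C_0$. If $H(C_0)$ vanishes in defect $r$, then $H(C)$ vanishes in defect $r$, and $H(C)\to H(C_0)$ is onto in defect $r-1$.
\end{lemma}
\begin{proof}
Construct a primitive, or a lift, one order in $y$ at a time. Each obstruction has coefficients in the defect $r$ part of $H(C_0)$.
\end{proof}

In particular, quasi-isomorphisms and homotopy equivalences are detected modulo $y$.

The crossings $\sigma_i$ and $\sigma_i^{-1}$ are $y$-ified by $D=b+(y_i-y_{i+1})b^*$ and $D=b^*+(y_i-y_{i+1})b$ respectively, and they remain mutually inverse. There are closed maps
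\begin{equation}
\label{crossing change}
\sigma_i^{-1}\longrightarrow\sigma_i,\qquad \sigma_i\longrightarrow\sigma_i^{-1}.
\end{equation}
The first is the identity on $\one$ and $y_i-y_{i+1}$ on $e_i$. The second is $y_i-y_{i+1}$ on $\one$ and the identity on $e_i$. Both composites equal $y_i-y_{i+1}$.

A \emph{$y$-ified projector} is a closed map $\one\to\PP_n$ of $y$-ified complexes that is a projector modulo $y$. One will be constructed in Section \ref{sec_ring}. By Lemma \ref{complete} it is unique up to equivalence, and we define
\[\widetilde R_n:=H\End^y(\PP_n)\cong H\Hom^y(\one,\PP_n).\]
This is an algebra over $\kk[X_1,\dots,X_n,y_1,\dots,y_n]$ with three formal properties.
\begin{enumerate}[I.]
\item It is graded commutative, and the same holds if the $y_i$ are specialized before taking homology. Indeed, the two equivalences $\PP_n\to\PP_n\PP_n$ given by $\iota$ agree on $\one$, so they are homotopic, and the Eckmann--Hilton argument applies.
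\item It has automorphisms permuting the pairs $(X_i,y_i)$ arbitrarily, because $\sigma_i\PP_n\sigma_i^{-1}$ is again a $y$-ified projector.
\item Any $m$ adjacent strands give a ring map $\widetilde R_m\to\widetilde R_n$. It comes from a map of dg algebras, because $(\one\sqcup\PP_m\sqcup\one)\PP_n$ is again a $y$-ified projector.
\end{enumerate}

\subsection{The Infinite Twist as Spectral Projector}
\label{sec_spectral}

We recall the spectral arc algebra $\Hs_n$ of Lawson, Lipshitz and Sarkar \cite{LLS}, which builds on \cite{HKK}. Let $\mathcal S$ be the multicategory whose algebras are the categories having the circle-free diagrams as objects. Its objects are pairs $(a,b)$ of diagrams. In the \emph{thickening} of $\mathcal S$, a multimorphism is a tree of composable multimorphisms, and two trees with the same composite are uniquely isomorphic.

The construction sends $(a,b)$ to the set of labelings of the circles of $\bar ab$ by $1$ and $x$. A tree determines a cobordism $\Sigma$, and it is sent to a matrix of finite sets whose cardinalities are the matrix entries of Khovanov's map for $\Sigma$. Isomorphisms of trees are sent to bijections, which encode the ladybug matching. The sets and the bijections are products over the components of $\Sigma$, and each factor involves only the labels on its own component. Elmendorf--Mandell $K$-theory and rectification \cite{EM} turn these data into a $q$-graded spectral category $\Hs_n$.

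The morphism spectra of $\Hs_n$ are wedges of $0$-spheres, and their homology is the arc algebra at $h=0$. Every tangle gives an $\Hs_n$-module whose chain complex is its Khovanov complex.

Stoffregen and Willis \cite{SW} show that the normalized modules of the twists converge to a spectral projector $\one\to\Ps_n$. Its cofiber is built from turnback diagrams, and $\Hom(a,\Ps_n)\simeq0$ for each turnback diagram $a$. In other words, $\Ps_n$ is the localization of $\one$ away from the turnback diagrams. With our normalization of $q$,
\[E_n:=\End(\Ps_n)\simeq\Hom(\one,\Ps_n)\simeq\X(\overline{\T^\infty}).\]
Thus $K_n$ is the homology of $\End(\PP_n)$ at $2=h=y_1=\dots=y_n=0$.

\section{Proving Theorem \ref{ring}}
\label{sec_ring}

\subsection{An Overview}

Introduce the polynomials
\[u(z)=\sum_{k<n}u_kz^k,\qquad p_n(z)=\prod_{i\le n}(z-y_i),\qquad f(z)=\sum_{j<n}f_jz^j:=u(z)(u(z)-h)\bmod p_n(z),\]
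where ``mod'' denotes the remainder. Let $M_n=\kk[y_1,\dots,y_n,u_0,\dots,u_{n-1}]/(f_0,\dots,f_{n-1})$. The following is the 2-local form of a result proved over $\mathbb Q$ in \cite{BGHW}.

\begin{proposition}
\label{deformed}
A $y$-ified projector exists, and $\widetilde R_n\cong M_n$ with $X_i=u(y_i)$.
\end{proposition}

We prove this by induction on $n$, using an infinite braid in which the last strand winds around the others. We then set $y=0$ to get a basis of $K_n$. Finally we set the $y_i$ equal in pairs, which reduces the computation of $\xi_j^2$ to two strands.

\subsection{The Details}

For $n\ge2$ write $\bar u$ and $\bar f$ for the polynomials belonging to $M_{n-1}$, and put
\[A=M_{n-1}[y_n],\qquad \pi=p_{n-1}(y_n).\]
As $\pi$ is monic in $y_n$, it is not a zero divisor in $A$. There is a unique $g\in A$ with $\bar u(y_n)(\bar u(y_n)-h)=\pi g$.

\begin{lemma}
\label{model}
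The substitution $u=\bar u+vp_{n-1}$ gives
\begin{equation}
\label{model eqn}
M_n\cong A[v]\big/\big(\pi v^2+(2\bar u(y_n)-h)v+g\big).
\end{equation}
The filtration by degree in $v$ has quotients $A,\ A,\ A/\pi,\ A/\pi,\dots$. The ring $M_n$ is free over $\kk$, and the Koszul complex of $f_0,\dots,f_{n-1}$ resolves it, also after setting $h=0$ or $2=0$.
\end{lemma}
\begin{proof}
We have $f=\bar f+f_{n-1}p_{n-1}$, so we may replace $f_0,\dots,f_{n-2}$ by the coefficients of $\bar f$. Modulo these, $f_{n-1}$ is the value of $u(u-h)/p_{n-1}$ at $z=y_n$, which is the quadratic in (\ref{model eqn}). Its leading coefficient $\pi$ is not a zero divisor. So the quadratic is not one either, and the filtration is as stated. Both $A$ and $A/\pi$ are free over $M_{n-1}$, and the rest follows by induction.
\end{proof}

Suppose Proposition \ref{deformed} holds for some $n$, and let $\ell_1,\dots,\ell_r$ be part of a basis of the linear forms in $y$. The dg algebra $\End^y(\PP_n)/(\ell)$ is quasi-isomorphic to $\End^y(\PP_n)\otimes\bigwedge[\eta_1,\dots,\eta_r]$ with $d\eta_i=\ell_i$. Filtering by degree in the $\eta_i$ gives a multiplicative spectral sequence. Its $E^2$ page is a $\Tor$ algebra of $M_n$ over the ring of polynomials in $y$. By Lemma \ref{model} it has the form
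\begin{equation}
\label{ss}
E^2=H\Big(\kk[y,u]/(\ell)\otimes\textstyle\bigwedge[\xi_0,\dots,\xi_{n-1}],\ d\xi_j=f_j\Big)\ \Longrightarrow\ H\big(\End^y(\PP_n)/(\ell)\big).
\end{equation}
The differential $d^s$ lowers the degree in the $\xi_j$ by $s$. The same holds with $h=0$ or $2=0$.

The elements $h$ and $u_k$ have defect 2, and the $\xi_j$ have defect 3. So, taking all $y_i=0$, we find:
\begin{equation}
\label{low defect}
H\End(\PP_n)\text{ vanishes in defect $1$ and in negative defects, and $h\ne0$ in it, even over $\F[h]$.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{deformed}]
For $n=1$ take $\PP_1=\one$. Now let $n\ge2$ and assume the result for $n-1$. Write
\[\PP'=\PP_{n-1}\sqcup\one,\qquad e=e_{n-1},\qquad \sigma=\sigma_{n-1},\qquad L=L_n=\sigma_{n-1}\cdots\sigma_1\sigma_1\cdots\sigma_{n-1}.\]
Apply the maps (\ref{crossing change}) to the first $n-1$ crossings of $L$. After adjusting a sign, this gives closed maps $\rho:\one\to L$ and $\Psi:L\to\one$ with both composites homotopic to $\pi$. Modulo $y$, the map $\rho$ is a unit multiple of the inclusion of the term $\one$, since it has degree zero and is invertible modulo turnback diagrams.

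Let $J_k=H\Hom^y(\one,\PP'L^k)$. The dg algebra $\mathbf A=\End^y(\PP_{n-1})[[y_n]]$ acts on these complexes. Its homology is $A$, because $M_{n-1}$ has $q$-degree bounded above in each defect. Let $\bar A$ be the homology of $\mathbf A/(y)$, which satisfies (\ref{low defect}). We have $J_0=H\End^y(\PP')=A\oplus AX_n$.

Pulling $e$ through $L_{n-1}L_n$ takes $2n-4$ Reidemeister II moves and two Reidemeister I moves. With $\mathbf d=(2n,2n-2)$, we therefore have modulo $y$
\begin{equation}
\label{pull}
Le\simeq L_{n-1}^{-1}e\{\mathbf d\},\qquad eL\simeq eL_{n-1}^{-1}\{\mathbf d\},\qquad \PP'L^ke\simeq\PP'e\{k\mathbf d\}.
\end{equation}

\medskip\noindent\emph{Step 1: the module $J_1$.}
Work first modulo $y$, and resolve the first crossing of $L=\sigma L_{n-1}\sigma$. This gives a subcomplex of $\Hom(\one,\PP'L)$, namely
\[\Hom(\one,\PP'L_{n-1}\sigma)\simeq\Hom(\one,\PP'\sigma).\]
By a Reidemeister I move its homology is free over $\bar A$ on the class $\rho$. This class is killed by $bb^*=X_{n-1}-X_n$. The quotient complex is
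\[\Hom(\one,\PP'eL_{n-1}\sigma)\{1,1\}\simeq\Hom(\one,\PP'eL_{n-1}^{-1})\{\mathbf d-(1,0)\}\simeq\Hom(\one,\PP_{n-1})\{\mathbf d\}.\]
The first equivalence uses $e\sigma\simeq e\{2,1\}$ and (\ref{pull}). In the second, $\PP'$ absorbs $L_{n-1}^{-1}$ around the closure, and $\Hom(\one,\PP'e)\cong\Hom(\one,\PP_{n-1})\{1,0\}$.

It follows that, modulo $y$, the cone of $\rho:\mathbf A\to\Hom^y(\one,\PP'L)$ has homology free over $\bar A$ on one class of degree $\mathbf d$. By (\ref{low defect}) and Lemma \ref{complete} this class lifts, and the lift identifies the cone with $\mathbf A\{\mathbf d\}$ up to quasi-isomorphism. Since $A$ lies in even homological degrees, $J_1$ is free over $A$ on $\rho$ and a class $\alpha$ of degree $\mathbf d$. The corresponding homology modulo $y$ is free over $\bar A$ on the same two classes.

The class $\Psi(\alpha)\in J_0$ has degree $(2,0)$, so it equals $cX_n-a$ with $c\in\Z_{(2)}$ and $a\in A$. The map $\Psi$ is invertible once $\pi$ is inverted, so $c$ is a unit, and we rescale $\alpha$ to make $c=1$. Now $\Psi(\rho)=\pi$ and $\Psi(\alpha)=X_n-a$. Hence $\Psi:J_1\to J_0$ and $\rho:J_0\to J_1$ are injective, and
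\begin{equation}
\label{J1}
\pi\alpha=(X_n-a)\rho,\qquad J_1/\rho J_0\cong(A/\pi)\,\alpha.
\end{equation}
Reducing the first equation modulo $y$ and using $X_n\rho=X_{n-1}\rho$ shows that $a=X_{n-1}$ in $\bar A$.

\medskip\noindent\emph{Step 2: the cone of $\alpha$ kills turnbacks.}
Modulo $y$, both $\PP'$ and $\PP'L$ are killed by $e_1,\dots,e_{n-2}$ on either side. In particular $\alpha$ extends to a closed map $\tilde\alpha:\PP'\to\PP'L$ of $y$-ified complexes, uniquely up to homotopy. It commutes with $A$ up to homotopy, as one sees by applying $\Psi$. We claim that $\tilde\alpha e:\PP'e\to\PP'Le$ is an equivalence modulo $y$.

By (\ref{pull}) this map can be viewed as an endomorphism of $\PP'e$ of degree $(0,0)$. We have $\End(\PP'e)\simeq\Hom(e,\PP'e)$, and $\PP'$ has a model whose only term in degrees $t\le0$ is $\one$. So this endomorphism is a scalar in $\Z_{(2)}$. Suppose the scalar is even. Then over $\F[h]$ the map $(\Psi\tilde\alpha)e$ is null-homotopic. But this map is $X_n-X_{n-1}$, with both dots on the same arc of $e$, so it equals $h$ modulo 2. Then $h$ acts by zero on the homology of $\Hom(\one,\PP'e)\cong\Hom(\one,\PP_{n-1})\{1,0\}$, contrary to (\ref{low defect}). This proves the claim, so $\cone(\tilde\alpha)e_i\simeq0$ modulo $y$ for all $i$.

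\medskip\noindent\emph{Step 3: the limit.}
Let $\PP_n$ be the mapping telescope of $\PP'\to\PP'L\to\PP'L^2\to\cdots$, where each map applies $\rho$ on the right. It is a $y$-ified projector: modulo $y$ every stage is killed by $e_1,\dots,e_{n-2}$, and the limit is killed by $e$ because of (\ref{pull}).

Let $N_k=\Hom^y(\one,\PP'L^{k-1}\cone(\rho))$. Modulo $y$, the complex $L^{k-1}\cone(\rho)$ is equivalent to a complex of turnback diagrams. So Step 2 shows that $\tilde\alpha$ induces quasi-isomorphisms $N_k\{\mathbf d\}\to N_{k+1}$. By (\ref{J1}), $H(N_k)\cong A/\pi$, generated by $\tilde\alpha^{k-1}\alpha$. These groups lie in even homological degrees, so we get exact sequences
\[0\to J_{k-1}\to J_k\to A/\pi\to0.\]
Since $\mathbf d$ has defect 2, the lowest defect in $H(N_k/(y))$ tends to infinity with $k$. By Lemma \ref{complete}, the map $J_k\to\widetilde R_n$ is an isomorphism in any given defect once $k$ is large.

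The map $\tilde\alpha$ acts on the left and $\rho$ acts on the right, so $\tilde\alpha$ induces an endomorphism $v$ of the telescope. We have shown that $\widetilde R_n$ is generated over $A$ by $v$, and that its filtration by degree in $v$ has quotients $A,\ A,\ A/\pi,\ A/\pi,\dots$. Moreover $X_n=a+\pi v$.

\medskip\noindent\emph{Step 4: the relation.}
We first arrange that $a=\bar u(y_n)$. For $n=2$, the element $a$ is a combination of $h$ and $X_1$ for degree reasons, and so $a=X_1$ by Step 1. For $n>2$, the difference $X_2-X_1$ is divisible by $y_2-y_1$ in $\widetilde R_{n-1}$. By properties II and III, $X_n-X_i$ is divisible by $y_n-y_i$ in $\widetilde R_n$ for each $i<n$. Hence so is $a-\bar u(y_n)$. The defect 2 part of $\widetilde R_n$ is free over $\Z_{(2)}[y]$ on $h$, the coefficients of $\bar u$, and $v$. Therefore $a-\bar u(y_n)=\pi a'$ with $a'\in A$, and we replace $\alpha$ by $\alpha+a'\rho$.

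Now $\Psi\big((X_n+a-h)\alpha+g\rho\big)=X_n(X_n-h)-a(a-h)+\pi g=0$. Since $\Psi$ is injective, we obtain $(\pi v+2a-h)v+g=0$ in $\widetilde R_n$. By Lemma \ref{model} this gives a ring map $M_n\to\widetilde R_n$ that is an isomorphism on filtration quotients. It sends $u(y_i)$ to $X_i$ for every $i$.
\end{proof}

From now on we set $2=h=0$, unless stated otherwise. Since $M_n$ is free over $\kk$, the homology of $\End^y(\PP_n)$ becomes
\begin{equation}
\label{Rn}
R_n=\F[y,u]/(f_0,\dots,f_{n-1}),\qquad f(z)=\sum_ku_k^2z^{2k}\bmod p_n(z),\qquad x_i=u(y_i).
\end{equation}
Its defect 2 part is free over $\F[y]$. So the map $R_m\to R_n$ of property III sends the polynomial $u$ of $R_m$ to the remainder of $u$ modulo $\prod(z-y_i)$, the product being over the $m$ strands in question. The same rule applied to $\xi(z)=\sum\xi_jz^j$ lifts this map to the Koszul resolutions, and so describes the induced map on (\ref{ss}).

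\begin{proof}[Proof of Theorem \ref{ring}]
At $y=0$ we have $f_{2k}=u_k^2$, and $f_j=0$ for odd $j$. So the $E^2$ page of (\ref{ss}) is
\begin{equation}
\label{E2}
K_n^0\otimes\textstyle\bigwedge[\xi_j: j\text{ odd}],\qquad\text{where } K_n^0=\F[u]/(u_k^2:2k<n).
\end{equation}
It is generated in $\xi$-degrees 0 and 1, so the spectral sequence collapses. This gives the stated basis, and identifies $K_n^0$ with the image of $R_n\to K_n$. The $u_k$ span defect 2 and the $\xi_j$ span defect 3, so each is the only nonzero class of its degree. Commutativity is property I. It remains to compute $\xi_j^2$, and by naturality we may assume $n=2m$.

For $n=2$ the projector is $\cdots\to e_1\to e_1\to\one$, with all differentials equal to $x_1+x_1'$ except for the final saddle. For $r\ge2$ let $S_r$ be the endomorphism that raises $t$ by $r$, using the saddle on $\one$ and the identity on each copy of $e_1$. It is a chain map, and it is nonzero in homology. So $u_1=S_2$, $\xi_1=S_3$ and $\xi_1^2=S_6=u_1^3$.

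For general $m$, specialize $y_{2i-1}=y_{2i}=\lambda_i$ and call the resulting homology $R_n'$. Now $p_n$ is a polynomial in $z^2$. So $f_j=0$ for odd $j$, while $f_{2k}$ is $u_k^2$ plus an $\F[\lambda]$-combination of the $u_l^2$ with $l\ge m$. As before (\ref{ss}) collapses. Thus $R'_n$ is a commutative ring, free over $\F[\lambda]$ on the same monomials as $K_n$. The relation $\xi_1^2=u_1^3$ still holds in $R_2'$, where $u_1^3$ is the only nonzero class of its degree. Its image under the map $R_2'\to R_n'$ for the $i$th pair of strands is
\begin{equation}
\label{pairs}
\sum_{j\text{ odd}}\xi_j^2\lambda_i^{2j-2}=u'(\lambda_i)^3 .
\end{equation}

Write $u(z)^2=V(z^2)$ and $u'(z)=U(z^2)$. Then $V'=U^2$ and $V(\lambda_i^2)=0$, so the right side of (\ref{pairs}) is $(VU)'(\lambda_i^2)$. In characteristic 2 we have $(VU)'(w)=G(w^2)$ for a polynomial $G$. Equation (\ref{pairs}) says that $\sum_j\xi_j^2\omega^{(j-1)/2}$, a polynomial in $\omega$ of degree less than $m$, agrees with $G(\omega)$ at the $m$ points $\omega=\lambda_i^4$. Since $R_n'$ is torsion-free over $\F[\lambda]$, this polynomial is the remainder of $G$ modulo $\prod(\omega-\lambda_i^4)$. Setting $\lambda=0$, we find that $\xi_j^2$ is the coefficient of $w^j$ in $V(w)U(w)$. This is (\ref{ring eqn}), because the terms with $k<j/2$ vanish in $K_n$.
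\end{proof}

\section{Proving Theorem \ref{main}}
\label{sec_sq}

We first make the Steenrod algebra act on $R_n$, and then compute enough of this action to recover the one on $K_n$. All spectra are $q$-graded, $\otimes$ denotes the smash product, and modules are taken in the $\infty$-categorical sense. Consider the commutative monoid rings
\[\Omega=\Sph[x_1,\dots,x_n,x_1',\dots,x_n']=\Sigma^\infty_+\N^{2n},\qquad\Lambda=\Sph[x_1,\dots,x_n]=\Sigma^\infty_+\N^n.\]
We make $\Lambda$ an $\Omega$-algebra by sending both $x_i$ and $x_i'$ to $x_i$.

\subsection{Steenrod Squares on the Deformed Ring}

\begin{lemma}
\label{dots}
The dots at the $2n$ endpoints make $\Hs_n$ an $\Omega$-linear spectral category, and there is a map of $\Omega$-algebras $\Lambda\to\End(\one)$.
\end{lemma}
\begin{proof}
Enlarge $\mathcal S$ by labeling each multimorphism with an element of $\N^{2n}$, the labels adding under composition. Algebras over this multicategory are $\Omega$-linear categories. Send a labeled multimorphism to the original matrix of sets followed by the indicated dots. Here a dot is the partial map on labelings that changes a $1$ to an $x$.

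A labeled tree now gives a dotted cobordism $\Sigma$. All the copies of a given endpoint lie on one component of $\Sigma$, so the number of dots on each component depends only on the composite of the tree. The associated sets are still products over components. An undotted component contributes the same factor as before. A dotted component contributes a set with at most one element, since a dotted surface of positive genus induces the zero map.

To an isomorphism of trees, assign the original bijections on the undotted components and the unique bijections on the dotted ones. The coherence conditions can be checked one component at a time. They hold on undotted components by \cite{LLS}, and trivially on dotted ones. Applying $K$-theory and rectification gives an $\Omega$-linear category whose underlying spectral category is equivalent to $\Hs_n$.

On the object $(\one,\one)$ all the matrices are partial maps, namely the operations of the pointed monoid $\N^n_+/(x_1^2,\dots,x_n^2)$. The Barratt--Priddy--Quillen equivalence is induced by the inclusion of the sets with at most one element, so it is compatible with products and partial maps. Hence $\End(\one)$ is the suspension spectrum of this pointed monoid as an $\Omega$-algebra, and it receives a map from $\Lambda$.
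\end{proof}

Let $Y=\F[x_1,\dots,x_n,y_1,\dots,y_n]$ and $\mm=(y_1,\dots,y_n)\subset Y$. For a $Y$-module $M$ put
\[T(M):=\ker(\mm\otimes_YM\to M)=\Tor_1^{\F[y]}(M,\F).\]
By (\ref{E2}), $T(R_n)$ is the free $K_n^0$-module on the $\xi_j$ with $j$ odd. The collapsed spectral sequence gives an $R_n$-linear injection $\kappa:T(R_n)\to K_n/K_n^0$ with $\kappa(\xi_j)=\xi_j$.

\begin{proposition}
\label{action}
The Steenrod algebra acts on $Y$ and $R_n$, satisfying the Cartan formula, with the following properties.
\begin{enumerate}[(a)]
\item The maps $Y\to R_n\to K_n$ commute with the action.
\item $\Sq(x_i)=x_i$ and $\Sq(y_i)=y_i+x_iy_i^2$.
\item The map $\kappa$ commutes with the action, where $\mm\otimes_YR_n$ carries the diagonal action.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M$ be a $\Lambda$-module in an $\Omega$-linear category of module spectra. For any spectrum $k$, define a fiber sequence
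\begin{equation}
\label{Phi}
\Phi'_M(k)\longrightarrow\Phi_M(k):=\Hom_\Lambda(M,k\otimes M)\longrightarrow\Hom(M,k\otimes M),
\end{equation}
in which the second map forgets the $\Lambda$-module structure. All three terms are exact functors of $k$. Composition gives natural pairings
\[\Phi_M(k)\otimes\Phi_M(k')\to\Phi_M(k\otimes k'),\qquad \Phi'_M(k)\otimes\Phi_M(k')\to\Phi'_M(k\otimes k').\]
Take $k=H\F$. The maps $\Sq^i:H\F\to\Sigma^iH\F$ act on the long exact homotopy sequence of (\ref{Phi}). The Cartan formula holds for both pairings, since it is an identity between maps $H\F\otimes H\F\to\Sigma^iH\F$. All of this is natural for $\Omega$-linear functors that preserve colimits.

We apply it to three objects. The first is $\Lambda$ itself, in the $\Omega$-linear category of $\Lambda$-modules. By Lemma \ref{dots}, the functor $-\otimes_\Lambda\one$ carries it to the $\Hs_n$-module $\one$. Localization away from the turnback diagrams then carries $\one$ to $\Ps_n$. This localization preserves colimits because the turnback diagrams are compact. For $M=\Ps_n$ the last term of (\ref{Phi}) is $k\otimes E_n$, so we recover $K_n$ with its Steenrod action.

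Next we identify the other terms. The category $H\F\otimes\Hs_n$ is discrete, so it is the ordinary arc algebra $H$ over $\F[x,x']$. Resolve $\F[x]$ over $\F[x,x']$ by its Koszul complex. Then $H\F\otimes\Lambda\otimes_\Omega\Hs_n$ becomes the dg algebra
\[H[\theta]=H\otimes\textstyle\bigwedge[\theta_1,\dots,\theta_n],\qquad d\theta_i=x_i+x_i'.\]
A dg module over $H[\theta]$ that is bounded below and free over $H$ gives a $y$-ified complex, with $D=d+\sum y_i\theta_i$. By Koszul duality for the exterior algebra, derived maps over $H[\theta]$ and their compositions are computed by $\Hom^y$ (compare \cite[Section 2]{GHM}). Forgetting the $\theta_i$ amounts to setting $y=0$.

The module $H\F\otimes\one$ is discrete, so it is $\one$ with $\theta=0$. A semi-free model of $H\F\otimes\Ps_n$ gives a $y$-ified projector. Writing $\mathbf R=\End^y(\PP_n)$, we conclude that (\ref{Phi}) for $M=\Ps_n$ and $k=H\F$ is the sequence
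\[(y)\mathbf R\longrightarrow\mathbf R\longrightarrow\mathbf R/(y).\]
In the same way, for $M=\Lambda$ it is $\mm\to Y\to\F[x]$. The map between these sequences is the structure map of the $Y$-algebra $\mathbf R$. This defines the actions and proves (a).

For (c), let $G=H((y)\mathbf R)$. The equivariant map $\mm\to G$ and the second pairing give an equivariant map $\mm\otimes_YR_n\to G$ over $R_n$. It restricts to
\[T(R_n)\longrightarrow\ker(G\to R_n)\cong K_n/K_n^0,\]
where the isomorphism comes from the equivariant long exact sequence. Explicitly, if the $r_i\in\mathbf R$ are cycles with $\sum y_ir_i=dr$, this map sends $\sum y_i\otimes[r_i]$ to the class of $r$ modulo $y$. That is also the image in $K_n$ of the cycle $r+\sum r_i\eta_i$ in the complex defining (\ref{ss}). So the map is $\kappa$.

For (b), the class $x_i$ is defined for $k=\Sph$, so it is fixed by $\Sq$. For $y_i$ it suffices to treat $n=1$, since tensoring with the rings of the other variables carries that case to the general one. We may also invert $x$, as $\F[x,y]$ embeds in $\F[x^{\pm1},y]$. Then $M=\Sph[\Z]$, viewed as a module over
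\[\Sph[\Z]\otimes_{\Sph[\Z^2]}\Sph[\Z]\simeq\Sph[\Z\times S^1]\]
through the projection $\Z\times S^1\to\Z$. Therefore the part of $\Phi_M(k)$ in $q$-degree 0 is $\Hom_{\Sph[S^1]}(\Sph,k)=k^{\mathbb{CP}^\infty_+}$, naturally in $k$. So $\F[xy]\cong H^*(\mathbb{CP}^\infty;\F)$ as a module over the Steenrod algebra. This gives $\Sq(xy)=xy+x^2y^2$, which is (b).
\end{proof}

\subsection{Computing the Squares}

The ring $R_n$ has torsion over $\F[y]$, so the equations $x_i=u(y_i)$ do not directly determine $\Sq(u_k)$. We get around this with the ideal $I=(u_0^2,\dots,u_{n-1}^2)\subset R_n$. Three observations about it will be used.

\begin{enumerate}[(i)]
\item By (\ref{Rn}), the ring $Q:=R_n/I=\F[y][u]/(u_0^2,\dots,u_{n-1}^2)$ is free over $\F[y]$. In $Q[z]$ we have $u(z)^2=u'(z)^2=0$.
\item For $i>0$ the class $\Sq^i(u_k)$ has defect greater than 2, so it lies in $(u_0,\dots,u_{n-1})^2$. By the Cartan formula $\Sq(u_k^2)\equiv u_k^2$ modulo $I^2$. In particular the action passes to $Q$ and to $I/I^2$. The defect is bounded on both, so $\Sq$ is a finite sum there.
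\item The image of $I$ in $K_n^0$ lies in $q$-degrees at least $2n+4$. All the generators of $K_n$ lie in $q$-degrees at most $2n+2$.
\end{enumerate}

We let $\Sq$ act on polynomials in $z$ coefficientwise. Define polynomials over $Q$ by
\[\phi=z+z^2u,\qquad \tilde u=u+z^2uu',\qquad\tilde\phi=z+z^2\tilde u,\qquad\tilde p=\prod_i(z-\phi(y_i)).\]
Proposition \ref{action}(b) says that $\Sq(y_i)=\phi(y_i)$, so $\Sq(p_n)=\tilde p$. Since $u''=0$ in characteristic 2, observation (i) gives $\tilde u'=u'$ and $\phi^2=\tilde\phi^2=z^2$. Taylor's formula for an increment of square zero then gives
\begin{equation}
\label{inverse}
\tilde u(\phi(z))=\tilde u+z^2uu'=u(z),\qquad\tilde\phi(\phi(z))=z.
\end{equation}

\begin{lemma}
\label{even}
In $K_n[z]/(z^n)$ we have $\Sq(u)=u+z^2uu'$.
\end{lemma}
\begin{proof}
Apply $\Sq$ to the equations $u(y_i)=x_i$ in $Q$. The polynomial $\Sq(u)$ has degree less than $n$ and takes the value $x_i$ at $\phi(y_i)$. By (\ref{inverse}), $\tilde u$ takes the same values. Each difference $\phi(y_i)-\phi(y_j)$ is $y_i-y_j$ plus a nilpotent, so it is not a zero divisor in $Q$. Hence $\Sq(u)=\tilde u\bmod\tilde p$ over $Q$. Setting $y=0$ gives the claim modulo $I$, which is enough by (iii).
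\end{proof}

\begin{lemma}
\label{odd}
For odd $j<n$ we have $\Sq(\xi_j)\equiv\xi_j+\mu_j$ modulo $K_n^0$.
\end{lemma}
\begin{proof}
By Proposition \ref{action}(c), it is enough to prove $\Sq(\xi_j)=\xi_j+\mu_j$ in $T(R_n)$. As $Q$ is free over $\F[y]$, we have equivariant $R_n$-linear maps
\begin{equation}
\label{conormal}
T(R_n)\xleftarrow{\ \cong\ }T(I)\longrightarrow T(I/I^2).
\end{equation}

Let $W$ be the free $Q$-module on symbols $w_k$ that stand for the $u_k^2$. Extend $\Sq$ from $Q$ to $W$ by fixing the $w_k$. By (ii), the surjection $W\to I/I^2$ is equivariant. By (\ref{Rn}), its kernel $F$ is spanned by the coefficients $F_0,\dots,F_{n-1}$ of
\[F(z)=w(z)\bmod p_n(z),\qquad\text{where } w(z)=\sum_kw_kz^{2k}.\]
They form a basis of $F$ over $Q$, since $F(y_i)=w(y_i)$ and $\det(y_i^{2k})\neq0$. The snake lemma gives an equivariant isomorphism
\[T(I/I^2)\cong\ker(F/\mm F\to W/\mm W).\]
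This kernel is free over $Q/\mm Q$ on the $F_j$ with $j$ odd. The modules $I$ and $I/I^2$ agree in defect 4, so (\ref{conormal}) sends $\xi_j$ to $F_j$. Thus (\ref{conormal}) is reduction modulo $I$. By (iii) it is injective in the $q$-degree of $\xi_j$, so we need only compute $\Sq(F_j)$ in $F/\mm F$.

The polynomial $\Sq(F)(z)$ is the remainder of $w(z)$ modulo $\tilde p$. Substitute $\tilde\phi(z)$ for $z$ in the congruence $w\equiv F\pmod{p_n}$. We have $w(\tilde\phi(z))=w(z)$, because $\tilde\phi^2=z^2$. Also $p_n(\tilde\phi(z))$ is divisible by $\tilde p$, because $\tilde\phi(z)-y_i$ vanishes at $z=\phi(y_i)$ by (\ref{inverse}). Therefore
\[\Sq(F)(z)=F(\tilde\phi(z))\bmod\tilde p=\big(F(z)+z^2\tilde u(z)F'(z)\big)\bmod\tilde p.\]
Modulo $\mm$ we have $\tilde p=z^n$. The polynomial $F'(z)=\sum_{b\text{ odd}}F_bz^{b-1}$ is even in $z$, and $\tilde u$ has the same odd part as $u$. So for odd $j$ the coefficient of $z^j$ is $F_j+\sum u_aF_b$, summed over odd $a,b$ with $a+b=j-1$.
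\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The statements about generators were proved with Theorem \ref{ring}. The coefficient of $z^{j+1}$ in $z^2uu'$ is $\sum u_au_b$, summed over $a+b=j$ with $b$ odd. For odd $j$ this is $\tau_j$. For even $j$ the terms cancel in pairs, except possibly for $u_{j/2}^2=0$. So Lemma \ref{even} gives the formulas for the $u_k$.

The ring $K_n^0$ lies in even homological degrees. Hence Lemma \ref{odd} gives $\Sq^2\xi_j=\mu_j$, and $\Sq^{2i}\xi_j=0$ for $i\ge2$.

To find $\Sq^1$, use Proposition \ref{deformed} over $\Z_{(2)}$. At $h=y=0$, the relation $f_j=0$ says that $\tau_j$ lifts to a class in $H_*(E_n;\Z_{(2)})$ that is killed by 2. So $\tau_j$ is in the image of the Bockstein $\Sq^1$. It is nonzero in $K_n$, and $\xi_j$ is the only nonzero class of the required degree. Thus $\Sq^1\xi_j=\tau_j$.

We next note that
\begin{equation}
\label{cancel}
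\sum u_a\tau_b=0\qquad\text{and}\qquad\sum u_a\mu_b=0,
\end{equation}
where both sums are over odd $a,b$ with $a+b=j-1$. Indeed, on expanding, each term contains two factors $u_a$ and $u_{a'}$ with odd indices. The terms with $a\ne a'$ cancel in pairs, and the others vanish since $2a<n$. The relation $\Sq^{2i+1}=\Sq^1\Sq^{2i}$ now gives $\Sq^3\xi_j=\Sq^1\mu_j=0$, and shows that all higher odd squares vanish on $\xi_j$. This proves (\ref{main eqn}).

By (\ref{main eqn}) and (\ref{cancel}), the classes $\tau_j$ and $\mu_j$ are fixed by $\Sq$. So $\Sq\circ\Sq$ fixes every generator, and $\Sq$ is an involution of $K_n$. For a finite spectrum, the total square on cohomology is the inverse transpose of the total square on the cohomology of the dual. Applying this in each $q$-degree gives the last claim.
\end{proof}

\section{Consequences for Positive Braids}
\label{sec_cor}

We finish by reading off from Theorem \ref{main} which operations occur.

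\begin{corollary}
\label{range}
On $K_n$, the operation $\Sq^i$ is nonzero for $i\le n/2$ and is zero for $i>2(n-1)$.
\end{corollary}
\begin{proof}
Using $u_a^2=0$ for $2a<n$, induction on $k$ gives
\[\tau_1\tau_5\cdots\tau_{4k-3}=u_0u_1\cdots u_{2k-1}\qquad(4k-3<n).\]
The Cartan formula then yields
\begin{align*}
\Sq^{2k}(u_2u_6\cdots u_{4k-2})&=u_0u_1\cdots u_{2k-1}&&(n\ge4k-1),\\
\Sq^{2k+1}(u_2u_6\cdots u_{4k-2}\,\xi_{4k+1})&=u_0u_1\cdots u_{2k+1}&&(n\ge4k+2).
\end{align*}
The right sides are basis elements, which proves the first claim.

We have $\tau_j^2=0$, so $\Sq$ fixes every $u_k^2$. Each basis monomial is therefore a fixed class times a product of distinct elements from among the $n-1$ generators $u_2,u_4,\dots,\xi_1,\xi_3,\dots$. No square beyond $\Sq^2$ is nonzero on any of these generators, which proves the second claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{all squares}]
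By Theorem \ref{main} and Corollary \ref{range}, $\Sq^i$ is nonzero on the cohomology of $\X(\overline{\T^\infty})$ in some $q$-degree. By \cite[Theorem 1.3 and Section 4]{IW}, in each fixed normalized $q$-degree the spectrum $\X(\overline{\B_\ell})$ is equivalent to $\X(\overline{\T^\infty})$ for all large $\ell$.
\end{proof}

In particular, the Khovanov spectra of torus knots have indecomposable wedge summands whose homology is spread over arbitrarily long ranges of degrees. On the other hand, most of the Steenrod algebra acts trivially in the limit.

\begin{corollary}
The annihilator of $\bigoplus_nK_n$ in the Steenrod algebra is spanned by the Milnor basis elements $\Sq(r_1,r_2,\dots)$ with $(r_2,r_3,\dots)\ne0$. In particular, every Milnor primitive $Q_i$ with $i\ge1$ acts by zero.
\end{corollary}
\begin{proof}
Since $\tau_j$ and $\mu_j$ are fixed by $\Sq$, every operation of degree at least 3 kills every generator. The listed elements have degree at least 3, and each term in the coproduct of one of them has a listed element as a factor. So they kill all products. In each degree the only remaining Milnor basis element is $\Sq^i$, which acts nontrivially by Corollary \ref{range}.
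\end{proof}

\begin{remark}
For $n=3$, the operations on generators are $\Sq^2u_2=\Sq^1\xi_1=u_0u_1$. The first of these is the operation $\Sq^2:\Kh^{2,11}\to\Kh^{4,11}$ that Lipshitz and Sarkar \cite{LS2} computed for $T(3,4)$. Their calculation was not used above, so it is an independent check on Proposition \ref{action}(b). The first new operations on generators are $\Sq^2\xi_3=u_1\xi_1$ on four strands and $\Sq^2u_4=u_0u_3+u_1u_2$ on five.
\end{remark}

\begin{thebibliography}{BGHW}

\bibitem[BGHW]{BGHW} W. Ballinger, E. Gorsky, M. Hogancamp and J. Wang, \emph{Stable deformed $\mathfrak{gl}_N$ homology of torus knots}, arXiv:2507.00175.

\bibitem[BN]{BN} D. Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005).

\bibitem[BS]{BS} J. Batson and C. Seed, \emph{A link-splitting spectral sequence in Khovanov homology}, Duke Math. J. 164 (2015).

\bibitem[CK]{CK} B. Cooper and V. Krushkal, \emph{Categorification of the Jones--Wenzl projectors}, Quantum Topol. 3 (2012).

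\bibitem[EM]{EM} A. Elmendorf and M. Mandell, \emph{Rings, modules, and algebras in infinite loop space theory}, Adv. Math. 205 (2006).

\bibitem[GH]{GH} E. Gorsky and M. Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, arXiv:1712.03938.

\bibitem[GHM]{GHM} E. Gorsky, M. Hogancamp and A. Mellit, \emph{Tautological classes and symmetry in Khovanov--Rozansky homology}, arXiv:2103.01212.

\bibitem[GOR]{GOR} E. Gorsky, A. Oblomkov and J. Rasmussen, \emph{On stable Khovanov homology of torus knots}, arXiv:1206.2226.

\bibitem[H1]{Hog} M. Hogancamp, \emph{A polynomial action on colored $\mathfrak{sl}(2)$ link homology}, arXiv:1405.2574.

\bibitem[H2]{Hog2} M. Hogancamp, \emph{Categorified Young symmetrizers and stable homology of torus links}, arXiv:1505.08148.

\bibitem[HKK]{HKK} P. Hu, D. Kriz and I. Kriz, \emph{Field theories, stable homotopy theory, and Khovanov homology}, Topology Proc. 48 (2016).

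\bibitem[IW]{IW} G. Islambouli and M. Willis, \emph{The Khovanov homology of infinite braids}, arXiv:1610.04582.

\bibitem[LLS]{LLS} T. Lawson, R. Lipshitz and S. Sarkar, \emph{Khovanov spectra for tangles}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[LS1]{LS} R. Lipshitz and S. Sarkar, \emph{A Khovanov stable homotopy type}, J. Amer. Math. Soc. 27 (2014).

\bibitem[LS2]{LS2} R. Lipshitz and S. Sarkar, \emph{A Steenrod square on Khovanov homology}, J. Topol. 7 (2014).

\bibitem[LOS]{LOS} A. Lobb, P. Orson and D. Sch\"utz, \emph{A Khovanov stable homotopy type for colored links}, Algebr. Geom. Topol. 17 (2017).

\bibitem[R]{Roz} L. Rozansky, \emph{An infinite torus braid yields a categorified Jones--Wenzl projector}, Fund. Math. 225 (2014).

\bibitem[SW]{SW} M. Stoffregen and M. Willis, \emph{Jones--Wenzl projectors and the Khovanov homotopy of the infinite twist}, arXiv:2402.10332.

\bibitem[W]{Wil} M. Willis, \emph{Stabilization of the Khovanov homotopy type of torus links}, Int. Math. Res. Not. (2017).

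\end{thebibliography}

\end{document}
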